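\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\def\P{{\mathbb P}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Qu}[Thm]{Question}
\newtheorem{Remk}[Thm]{Remark}
\newtheorem{Fact}[Thm]{Fact}

\begin{document}

\title[Degree bounds in higher Castelnuovo theory]
{Degree bounds for points and varieties cut out by quadrics
and higher Castelnuovo theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number $d$ of points in linearly general position in $\P^r$
which lie on $r+\mu$ independent quadrics with finite intersection. For points
in uniform position, Eisenbud, Green and Harris conjectured an exact bound,
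of size about $\sqrt{2\mu}\,2^{r-\sqrt{2\mu}}$. Their conjecture on Hilbert
functions, now a theorem, gives only a bound larger than $2^{r-1}$ when $\mu<r$.

We prove that $d\le(1+\sqrt{\mu})\,2^{r-\sqrt{\mu}}$ for all $r$ and $\mu$,
in any characteristic other than two. Thus the geometric conjecture holds up
to a factor two in $\mu$. We also prove it exactly, in every $\P^r$, for
$\mu=3,4,5,7,8$. In characteristic zero the same bounds hold for the degree of
a nondegenerate variety of codimension $r$ cut out by quadrics.

\bigskip
\noindent\textit{Keywords:} higher Castelnuovo theory, linearly general
position, quadratic equations, graded Clifford algebras.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Let $\Gamma\subset\P^r$ be a set of $d$ points in linearly general position.
Suppose that $\Gamma$ lies on $m$ linearly independent quadrics whose
intersection is finite. Then $m\ge r$, and we call
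\begin{equation}
\mu:=m-r
\end{equation}
the \textit{excess} of this system of quadrics. B\'ezout's theorem gives
$d\le 2^r$. A basic problem of higher Castelnuovo theory is to find how fast
this bound drops as the excess grows.

The classical results concern the largest values of $m$. Write $h_\Gamma$ for
the Hilbert function of $\Gamma$, and recall that $\Gamma$ is in
\textit{uniform position} if subsets of equal size have equal Hilbert
functions. In characteristic zero we have the following (see \cite{EH,Pe}).

\begin{itemize}
\item[(a)] {\it (Castelnuovo) If $d\ge 2r+3$ and $h_\Gamma(2)=2r+1$, then the
quadrics through $\Gamma$ cut out a rational normal curve.}
\item[(b)] {\it (Fano, Eisenbud--Harris) If $\Gamma$ is in uniform position,
$r\ge4$, $d\ge 2r+5$ and $h_\Gamma(2)=2r+2$, then they cut out an elliptic
normal curve.}
\end{itemize}

Petrakiev \cite{Pe} treated the next two values of $h_\Gamma(2)$ under the
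stronger hypothesis of symmetric position. Each of these results bounds $d$
when the quadrics have finite intersection. In 1993 Eisenbud, Green and Harris
proposed the following bound for all $m$ (we shift their indexing).

\begin{Conj}[{\cite[Section 1]{EGH}}]\label{conj}
Let $\Gamma$ be as above and in uniform position. Write
$\mu=\binom{\beta}{2}+\nu$ with $0\le\nu<\beta$. Then
\begin{equation}\label{conj_bd}
d\le(2\beta+2-\nu)\,2^{r-\beta-1}.
\end{equation}
In particular, $\mu\ge\binom{\beta}{2}$ implies $d\le(\beta+1)\,2^{r-\beta}$.
\end{Conj}

This is the \textit{geometric} conjecture of \cite{EGH}. The same paper
contains the better known \textit{algebraic} conjecture, on Hilbert functions
of ideals containing a regular sequence, which was recently proved in
characteristic zero by OpenAI \cite{OAI}. That theorem yields
\begin{equation}\label{old_bd}
d\le 2^{r-1}+2^{r-1-\mu}\qquad\textrm{for } 0\le\mu\le r-1,
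\end{equation}
and so settles Conjecture \ref{conj} for $\mu\le2$. As far as we know,
(\ref{old_bd}) has been the best bound in this range for arbitrary $r$ (see
\cite{AS} for a bound under an additional hypothesis, related to syzygies).
It takes no account of the position of the points, it is sharp when no position
is assumed (Example \ref{ex_star}), and it never reaches $2^{r-1}$.

To bring the position of the points into play, we work with linear forms whose
coefficients lie in a division algebra, and argue by
\begin{center}
\textit{descending from such forms to one linear form with central coefficients.}
\end{center}
Multiplication by this last form preserves a small space of functions on
$\Gamma$. General position then forces the space to contain all functions.

\medskip
\paragraph*{\textbf{Main results}}
Our first theorem applies to every $r$ and every $\mu$.

\begin{Thm}\label{main}
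Let $\Gamma\subset\P^r$ be a set of $d$ points in linearly general position,
lying on $r+\mu$ independent quadrics with finite intersection. If
$2\le\beta\le r$ and $\mu>(\beta-1)(\beta-2)$, then
\begin{equation}\label{main_bd}
d\le(\beta+1)\,2^{r-\beta},
\end{equation}
and $\Gamma$ imposes independent conditions on forms of degree $r-\beta+1$.
In particular, for every $\mu$,
\begin{equation}\label{sqrt_bd}
d\le(1+\sqrt{\mu})\,2^{r-\sqrt{\mu}}.
\end{equation}
\end{Thm}

The excess needed for (\ref{main_bd}) does not depend on $r$. It is less than
twice the conjectured value $\binom{\beta}{2}$, which cannot be lowered
(Example \ref{ex_sharp}). For small excess we obtain the exact answer.

\begin{Thm}\label{exact}
Conjecture \ref{conj} holds for $\mu=3,4,5,7,8$ and every $r$, and linearly
general position suffices. Explicitly, in these five cases $d$ is at most
\[
2^{r-1},\qquad 7\cdot2^{r-4},\qquad 3\cdot2^{r-3},\qquad
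9\cdot2^{r-5},\qquad 2^{r-2},
\]
respectively.
\end{Thm}

General linear sections carry both theorems over to varieties.

\begin{Cor}\label{var}
In characteristic zero, let $X\subset\P^N$ be a nondegenerate variety of
positive dimension and codimension $r\ge2$. Suppose that the intersection of
the quadrics containing $X$ has dimension $\dim X$, and put
$\mu=h^0(\mathcal I_X(2))-r$. Then $d=\deg X$ satisfies the bounds on $d$ in
Theorems \ref{main} and \ref{exact}. For instance, if $\deg X>2^{r-1}$, then
$X$ lies on at most $r+2$ independent quadrics.
\end{Cor}

We do not prove Conjecture \ref{conj} in full. The first case left open is
$\mu=6$; see Figure \ref{compare} and Subsection \ref{remarks}.

\begin{figure}[!htb]
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c|c|c|c|}
\mu&3&4&5&6&7&8\\ \hline
\textrm{bound (\ref{old_bd})}&\frac{9}{16}&\frac{17}{32}&\frac{33}{64}&
\frac{65}{128}&\frac{129}{256}&\frac{257}{512}\\ \hline
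\textrm{this paper}&\frac12&\frac7{16}&\frac38&\frac{11}{32}&\frac9{32}&
\frac14\\ \hline
\textrm{Conjecture \ref{conj}}&\frac12&\frac7{16}&\frac38&\frac5{16}&
\frac9{32}&\frac14\\ \hline
\end{array}
\]
\caption{Upper bounds for $d/2^r$ when $r\ge9$.}\label{compare}
\end{figure}

\paragraph*{\textbf{Organization of the paper}}
Section \ref{sec_cliff} constructs the division algebra, attaches a sequence of
integers to a system of quadrics, and proves the descent lemma. Theorem
\ref{main} is proved in Section \ref{sec_proofs}. Section \ref{sec_small} deals
with small excess and with varieties. Examples and open questions are collected
in Section \ref{sec_ex}.

\medskip
\paragraph*{\textbf{Notations and Conventions}}
\begin{itemize}
\item (Ground field) The field $k$ is algebraically closed of characteristic
$\ne2$, and $r\ge2$. Varieties are reduced and irreducible.
\item (General position) A finite set in $\P^r$ is in \textit{linearly general
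position} if it spans $\P^r$ and any $r+1$ of its points are independent.
\item (Scalars) For a $k$-vector space $U$ and a division $k$-algebra $\Delta$
we put $U_\Delta=U\otimes_k\Delta$. Subspaces, spans and dimensions in
$U_\Delta$ refer to the \textit{right} action of $\Delta$. If $U$ is a
commutative $k$-algebra, then $U$ is central in the ring $U_\Delta$.
\end{itemize}

\section{Graded Clifford algebras and their application}\label{sec_cliff}

Throughout this section $P=k[x_1,\ldots,x_r]$ and $V=P_1$. We fix a space
$Q\subset P_2$ of dimension $r+\mu$ with no common zero in $\P^{r-1}$, and let
$A=P/(Q)$. This is an Artinian algebra with $A_1=V$.

The idea of studying such an algebra through commuting linear forms with
coefficients in a division algebra is due to \cite{OAI}. We need a family of
such forms which is symmetric and whose members have mutually commuting
coefficients. For quadrics, Clifford algebras supply one directly, and no
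theorem of \cite{OAI} is used below.

\subsection{A brief review of graded Clifford algebras}

Choose a regular sequence $q_1,\ldots,q_r$ in $Q$. The \textit{graded Clifford
algebra} $C$ has generators $\gamma_1,\ldots,\gamma_r$ of degree one and central
generators $z_1,\ldots,z_r$ of degree two. Its relations are obtained by
comparing coefficients of the monomials in $x$ in
\[
(\gamma_1x_1+\cdots+\gamma_rx_r)^2=z_1q_1(x)+\cdots+z_rq_r(x).
\]
In other words, $C$ is the Clifford algebra of the quadratic form $\sum z_lq_l$
over $k[z_1,\ldots,z_r]$. It is free of rank $2^r$ over that ring, with the
ordered squarefree monomials in the $\gamma_i$ as a basis.

\begin{Fact}[{\cite{AL,LB}; see \cite[Theorem 2.3]{Va}}]\label{gldim}
Since $q_1,\ldots,q_r$ have no common zero in $\P^{r-1}$, the algebra $C$ has
global dimension $r$.
\end{Fact}

Put $n=r+2$. The word \textit{index} will mean an element of $\{1,\ldots,n\}$.
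Let $C^{\otimes n}$ be the ordinary tensor power over $k$, so that distinct
factors commute, and let $\gamma_{ai},z_{al}$ be the generators of the $a$-th
factor. Let $R$ be the polynomial ring in all the $z_{al}$, and let $F$ be its
field of fractions.

\begin{Lem}\label{division}
$\Delta:=C^{\otimes n}\otimes_RF$ is a division algebra.
\end{Lem}
\begin{proof}
The connected graded algebra $B=C^{\otimes n}$ is free of rank $2^{rn}$ over
$R$, hence noetherian. By Fact \ref{gldim} the trivial $C$-module $k$ has a
finite graded free resolution, and its $n$-th tensor power resolves $k$ over
$B$. So every finitely generated graded right $B$-module has a finite graded
free resolution. Its rank over $R$ is therefore a multiple of $2^{rn}$.

Let $f\in B$ be nonzero and homogeneous. The module $fB\subset B$ has positive
rank, hence rank $2^{rn}$. So the right annihilator of $f$ has rank zero, and it
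vanishes because $B$ is torsion-free over $R$. Thus $B$ is a domain. Then
$\Delta$ is a domain of finite dimension over $F$, hence a division algebra.
\end{proof}

Let $K\supset F$ be the centre of $\Delta$, and let $\Delta_a$ be the
$F$-subalgebra generated by $\gamma_{a1},\ldots,\gamma_{ar}$. The $\Delta_a$
generate $\Delta$, and $\Delta_a$ commutes with $\Delta_b$ for $a\ne b$. Every
permutation of the indices induces a $k$-algebra automorphism of $\Delta$. Define
\[
t_a=\gamma_{a1}x_1+\cdots+\gamma_{ar}x_r\in V_\Delta .
\]
In $P_\Delta$ these forms satisfy
\begin{equation}\label{square}
t_at_b=t_bt_a,\qquad t_a^2=z_{a1}q_1+\cdots+z_{ar}q_r .
\end{equation}
In particular $t_a^2=0$ in $A_\Delta$.

\begin{Lem}\label{polar}
For every index $a$ and every $y\in V_F$ there is $g\in\Delta_a$ with
\[
gt_a+t_ag=y\qquad\textrm{and}\qquad g^2\in F.
\]
\end{Lem}
\begin{proof}
For $\xi\in F^r$ put $g=\sum_i\xi_i\gamma_{ai}$. The Clifford relations give
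$g^2\in F$ and $gt_a+t_ag\in V_F$. If this linear form is zero, then
substituting $x=\xi$ gives $2g^2=0$, so $\xi=0$ by Lemma \ref{division}. Hence
the $F$-linear map $F^r\to V_F$, $\xi\mapsto gt_a+t_ag$, is bijective.
\end{proof}

\begin{Def}
A subspace $W$ of $V_\Delta$ or of $A_\Delta$ is \textit{$a$-stable} if
$\Delta_aW\subset W$. The elements of $V_K$ are called \textit{central forms}.
\end{Def}

\begin{Lem}\label{stable}
\begin{itemize}
\item[(a)] A proper $a$-stable subspace of $V_\Delta$ does not contain $t_a$.
\item[(b)] Any $r$ of the forms $t_1,\ldots,t_n$ are a basis of $V_\Delta$.
\item[(c)] A nonzero subspace of $V_\Delta$ which is $a$-stable for every $a$
contains a nonzero central form.
\end{itemize}
\end{Lem}
\begin{proof}
(a) An $a$-stable subspace containing $t_a$ contains $gt_a+t_ag$ for all
$g\in\Delta_a$. By Lemma \ref{polar} it contains $V$.

(b) Let $S$ be a set of fewer than $r$ indices and let $b\notin S$. The span of
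$\{t_a\}_{a\in S}$ is proper and $b$-stable, so it does not contain $t_b$.

(c) The subspace is stable under left multiplication by $\Delta$. Take a nonzero
$\ell=\sum x_i\delta_i$ in it with the fewest nonzero coefficients, scaled so
that one of them is $1$. For $\delta\in\Delta$, the form
$\delta\ell-\ell\delta$ lies in the subspace and has fewer nonzero coefficients.
So it is zero, and $\ell\in V_K$.
\end{proof}

\subsection{Applications to Artinian algebras}

For a set $S$ of at most $r$ indices, put
\[
J_S=\sum_{a\in S}t_aA_\Delta,\qquad N^S=A_\Delta/J_S .
\]
The graded right ideal $J_S$ is $b$-stable for $b\notin S$. By Lemma
\ref{stable} (b) we have $\dim N^S_1=r-|S|$, and $N^S=\Delta$ when $|S|=r$.
If $|S|<r$ and $b\notin S$, then left multiplication by $t_b$ is a square-zero
$\Delta$-linear endomorphism of $N^S$ with cokernel $N^{S\cup\{b\}}$. Let
\[
Z_{S,b}=\{\ell\in V_\Delta\mid t_b\ell\in J_S\}.
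\]
This subspace contains the independent forms $t_a$, $a\in S\cup\{b\}$.

\begin{Def}\label{defect}
For $1\le j\le r$, the \textit{$j$-th defect} of $A$ is
\[
u_j=\dim Z_{S,b}-(r-j+1),\qquad\textrm{where } |S|=r-j,\ b\notin S .
\]
\end{Def}

Permuting the indices shows that $u_j$ does not depend on $S$ and $b$. It is the
dimension of the homology of $t_b$ on $N^S$ in degree one, and
\begin{equation}\label{range}
0\le u_j\le j-1 .
\end{equation}
The defects play the role of the numbers of missing edges at the vertices of a
shifted graph in Kalai's algebraic shifting \cite{Ka}.

\begin{Prop}\label{count}
We have
\[
\sum_{j=1}^ru_j=\mu\qquad\textrm{and}\qquad
\dim_kA\le2^r\Big(1-\sum_{j=1}^r\frac{u_j}{2^j}\Big).
\]
\end{Prop}
\begin{proof}
Let $|S|=r-j$ and $b\notin S$. Then
\[
\dim N^S_2-\dim N_2^{S\cup\{b\}}=\dim t_bN^S_1=r-\dim Z_{S,b}=j-1-u_j .
\]
Summing along a chain of sets from $\emptyset$ to $\{1,\ldots,r\}$ gives
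$\dim_kA_2=\binom r2-\sum u_j$. On the other hand
$\dim_kA_2=\binom{r+1}2-(r+\mu)=\binom r2-\mu$.

If $H$ is the total homology of $t_b$ on $N^S$, then
\[
\dim N^S=2\dim N^{S\cup\{b\}}-\dim H\le2\dim N^{S\cup\{b\}}-u_j .
\]
Divide by $2^j$ and sum along the same chain to get the inequality.
\end{proof}

\subsection{Descent to central forms}

The next lemma produces a central form from a family of subspaces whose
neighbouring members differ as little as possible.

\begin{Lem}[Descent]\label{descent}
Let $0\le s<w\le r-2$. Suppose that for each set $S$ of $s$ indices we have a
subspace $W_S\subset V_\Delta$ of dimension $w$, such that
\begin{itemize}
\item[(i)] $t_a\in W_S$ for $a\in S$;
\item[(ii)] $W_S$ is $b$-stable for $b\notin S$;
\item[(iii)] $W_{S'}\subset W_S+t_b\Delta$ whenever $b\notin S$,
$S'\subset S\cup\{b\}$ and $|S'|=s$.
\end{itemize}
Then $\bigcap_SW_S$ contains a nonzero central form.
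\end{Lem}
\begin{proof}
We use induction on $s$. The case $s=0$ is Lemma \ref{stable} (c). Let $s\ge1$,
fix a set $T$ of $s-1$ indices, and write $W^a=W_{T\cup\{a\}}$ for $a\notin T$.
There are at least three indices outside $T$; let $a,b,c$ be any three distinct
ones.

By (ii) and Lemma \ref{stable} (a), $t_b\notin W^a$. By (i) and (iii),
$W^a+W^b=W^a+t_b\Delta$. Hence
\[
\dim(W^a+W^b)=w+1<r,\qquad\dim(W^a\cap W^b)=w-1 .
\]
The proper subspace $W^a+W^b$ is $c$-stable, so it does not contain $t_c\in W^c$.
Therefore $W^c\cap(W^a+W^b)$ has dimension at most $w-1$. It contains
$W^c\cap W^a$ and $W^c\cap W^b$, both of dimension $w-1$, so these two are
equal. It follows that
\[
W_T:=W^a\cap W^b
\]
does not depend on the choice of the distinct indices $a,b\notin T$.

The spaces $W_T$ have dimension $w-1$, and we claim that they satisfy
(i)--(iii) with $s-1$ in place of $s$. Condition (i) is clear. Given
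$c\notin T$, we may choose $a,b\ne c$, which gives (ii). For $b\notin T$ we have
$t_b\notin W_T$, so $W_{T\cup\{b\}}=W_T+t_b\Delta$. This space contains $W_{T'}$
for every $T'\subset T\cup\{b\}$ of size $s-1$, which gives (iii).

By induction $\bigcap_TW_T$ contains a nonzero central form. Since each $W_S$
contains some $W_T$, the lemma follows.
\end{proof}

\section{Proofs of main results}\label{sec_proofs}

Let $\Gamma$ be as in Theorem \ref{main}. Choose coordinates $x_0,\ldots,x_r$ so
that the hyperplane $x_0=0$ misses the intersection of the given $r+\mu$
quadrics, and regard $\Gamma$ as a subset of the affine space $x_0=1$. Let
$Q\subset P_2$ be spanned by the restrictions of these quadrics to $x_0=0$. Since
$\Gamma$ spans $\P^r$, no nonzero quadric through $\Gamma$ is divisible by
$x_0$. So $\dim Q=r+\mu$, and Section \ref{sec_cliff} applies to $A=P/(Q)$.
By construction,
\begin{equation}\label{affine}
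\textrm{each $q\in Q$ agrees on $\Gamma$ with a polynomial of degree at most one.}
\end{equation}
Filter the algebra $k^\Gamma$ of functions on $\Gamma$ by degree. By
(\ref{affine}) the associated graded algebra is a quotient of $A$, so
\begin{equation}\label{length}
d\le\dim_kA .
\end{equation}

\begin{Def}
For $1\le j\le r$, we say that $A$ has \textit{property $\mathbf C_j$} if there
are a nonzero central form $\ell$ and a set $S$ of $r-j$ indices such that
$V\ell\subset J_S$.
\end{Def}

\subsection{Inequalities between the defects}

Once the defects fall below the maximum allowed by (\ref{range}), they decrease
strictly until they vanish, unless a central form appears. This is analogous to
the connectedness theorems for generic initial ideals, where a gap forces a
common factor (see \cite{Gr2}).

\begin{Thm}\label{defects}
\begin{itemize}
\item[(a)] If $u_j=j-1$, then $A$ has property $\mathbf C_j$.
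\item[(b)] If $j<r$ and $u_j<j-1$, then $u_{j+1}\le u_j$.
\item[(c)] If $j<r$ and $0<u_{j+1}=u_j<j-1$, then $A$ has property
$\mathbf C_{j+1}$.
\end{itemize}
\end{Thm}
\begin{proof}
For a set $S$ of at most $r$ indices, let
\[
D_S=\{\ell\in V_\Delta\mid V\ell\subset J_S\}.
\]
This subspace contains $t_a$ for $a\in S$ and is $b$-stable for $b\notin S$.

Let $|T|<r$, $a\notin T$ and $\ell\in Z_{T,a}$. Given $x\in V$, Lemma
\ref{polar} provides $g\in\Delta_a$ with
\[
x\ell=g(t_a\ell)+t_a(g\ell).
\]
The first term lies in $J_T$, because $J_T$ is $a$-stable. The second lies in
$t_aA_\Delta$. If $\ell$ is central, then the second term equals $(t_a\ell)g$
and so lies in $J_T$ as well. Thus
\begin{equation}\label{ZD}
Z_{T,a}\subset D_{T\cup\{a\}},\qquad Z_{T,a}\cap V_K\subset D_T .
\end{equation}
Next, let $|S|<r$, $b\notin S$ and $\ell\in D_S$. Then
$t_b\ell=\sum_i\gamma_{bi}(x_i\ell)\in J_S$. Hence
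\begin{equation}\label{DZ}
D_S+t_b\Delta\subset Z_{S,b}.
\end{equation}

(a) Here $Z_{S,b}=V_\Delta$ for $|S|=r-j$. So $x_1\in D_S$ by the second
inclusion in (\ref{ZD}).

(b) Let $S=T\cup\{a\}$ with $|T|=r-j-1$ and $a\notin T$, and let $b\notin S$.
Since $u_j<j-1$, the subspace $Z_{S,b}$ is proper, and so is $D_S$. By Lemma
\ref{stable} (a), $t_b\notin D_S$. Now (\ref{ZD}) and (\ref{DZ}) give
\begin{equation}\label{chain}
r-j+u_{j+1}=\dim Z_{T,a}\le\dim D_S\le\dim Z_{S,b}-1=r-j+u_j .
\end{equation}

(c) Equality holds throughout (\ref{chain}). So, for all $T,a,b$ as in (b),
\begin{equation}\label{equal}
D_{T\cup\{a\}}=Z_{T,a},\qquad Z_{S,b}=D_S+t_b\Delta .
\end{equation}
We apply Lemma \ref{descent} to the spaces $D_S$, with $s=r-j$ and $w=r-j+u_j$.
Our hypothesis says that $s<w\le r-2$, and (i) and (ii) were noted above. For
(iii) we may assume $S'\ne S$, so that $S=T\cup\{a\}$ and $S'=T\cup\{b\}$. Since
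$J_T\subset J_S$, (\ref{equal}) gives
\[
D_{S'}=Z_{T,b}\subset Z_{S,b}=D_S+t_b\Delta .
\]
Hence $D_{T\cup\{a\}}=Z_{T,a}$ contains a nonzero central form. By (\ref{ZD})
this form lies in $D_T$, and $|T|=r-(j+1)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

General position enters through the following proposition.

\begin{Prop}\label{interp}
If $A$ has property $\mathbf C_j$, then $d\le(j+1)\,2^{r-j}$, and $\Gamma$
imposes independent conditions on forms of degree $r-j+1$.
\end{Prop}
\begin{proof}
Take $\ell$ and $S$ as in property $\mathbf C_j$. We work in the ring
$\Delta^\Gamma=k^\Gamma\otimes_k\Delta$ of $\Delta$-valued functions on
$\Gamma$, which has dimension $d$. Evaluation is a ring homomorphism
$P_\Delta\to\Delta^\Gamma$. Let $L$ be the image of $\Delta\oplus V_\Delta$.
By (\ref{affine}), $Q_\Delta$ maps into $L$.

\textit{Step 1: completing the squares.} By (\ref{square}) and (\ref{affine}),
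on $\Gamma$ we have $t_a^2=c_a-y_a$ for some $c_a\in F$ and $y_a\in V_F$. By
Lemma \ref{polar}, choose $g_a\in\Delta_a$ with $g_at_a+t_ag_a=y_a$ and
$g_a^2\in F$. Let $\tau_a\in\Delta^\Gamma$ be the function $t_a+g_a$. Then
\[
\tau_a^2=t_a^2+y_a+g_a^2=c_a+g_a^2
\]
is a constant in $F$. The $\tau_a$ commute with each other, since $\tau_a$ takes
its values in $\Delta_a$. Put
\[
\tau_T=\prod_{a\in T}\tau_a,\qquad M=\sum_{T\subset S}\tau_TL\subset\Delta^\Gamma .
\]
For $a\in S$ and $T\subset S$, the product $\tau_a\tau_T$ is an $F$-multiple of
some $\tau_{T'}$ with $T'\subset S$. In particular $\tau_aM\subset M$.

\textit{Step 2: the space $M$ is small.} Let $U\subset V_\Delta$ be a complement
to the span of $\{t_a\}_{a\in S}$, so that $\dim U=j$. Let $L'$ be the image of
$\Delta\oplus U$. As $L'$ contains the constants, we have
$L=L'+\sum_{a\in S}\tau_a\Delta$, and each $\tau_T\tau_a\Delta$ lies in some
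$\tau_{T'}L'$ with $T'\subset S$. So $M=\sum_{T\subset S}\tau_TL'$ and
\begin{equation}\label{small}
\dim M\le(j+1)\,2^{r-j}.
\end{equation}

\textit{Step 3: $\ell M\subset M$.} The inclusion $V\ell\subset J_S$ means that
in $P_\Delta$
\[
\ell V_\Delta\subset\sum_{a\in S}t_aV_\Delta+Q_\Delta .
\]
On $\Gamma$ we have $t_a=\tau_a-g_a$, so the right side maps into
$L+\sum_{a\in S}\tau_aL\subset M$. Also $\ell\Delta\subset L$. Hence
$\ell L\subset M$. Since $\ell$ is central,
$\ell M=\sum_{T\subset S}\tau_T\,\ell L\subset M$.

\textit{Step 4: $M=\Delta^\Gamma$.} Fix $p\in\Gamma$, and let $\Gamma_p$ be the
set of points of $\Gamma$ where the $K$-valued function $\ell$ equals $\ell(p)$.
This set lies in an affine hyperplane defined over $K$. Any $r+1$ points of
$\Gamma$ are affinely independent over $k$, hence over $K$. So $\Gamma_p$
consists of at most $r$ points, and they are affinely independent. Choose
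$\lambda\in L$ which is $1$ at $p$ and $0$ on the rest of $\Gamma_p$. By Step 3,
$M$ contains
\[
\Bigg(\prod_{\alpha\in\ell(\Gamma)\setminus\{\ell(p)\}}
\frac{\ell-\alpha}{\ell(p)-\alpha}\Bigg)\lambda ,
\]
which is the characteristic function of $p$. Thus $M=\Delta^\Gamma$.

The bound on $d$ now follows from (\ref{small}). Moreover, every element of $M$
is given by a polynomial of degree at most $|S|+1=r-j+1$. So the evaluation map
$P_{\le r-j+1}\to k^\Gamma$ is surjective after tensoring with $\Delta$, and
hence is surjective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The function $(x+1)2^{-x}$ decreases for $x\ge1$. So, by Proposition
\ref{interp}, it suffices to show that $A$ has property $\mathbf C_j$ for some
$j\ge\beta$.

Suppose not. Theorem \ref{defects} (a) gives $u_j\le j-2$ for all $j\ge\beta$.
By parts (b) and (c), the sequence $u_\beta,u_{\beta+1},\ldots$ decreases
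strictly until it reaches zero, and then stays zero. Together with (\ref{range})
and Proposition \ref{count}, this gives
\[
\mu=\sum_{j<\beta}u_j+\sum_{j\ge\beta}u_j
\le\binom{\beta-1}2+\binom{\beta-1}2=(\beta-1)(\beta-2),
\]
contrary to the hypothesis.

It remains to deduce (\ref{sqrt_bd}). For $\mu=0$ it is B\'ezout's bound. For
$\mu\ge1$ take $\beta=\lfloor\sqrt\mu\rfloor+1$. Then $2\le\beta\le r$, since
$\mu\le\binom r2$. Also $(\beta-1)(\beta-2)<\mu$ and $\beta>\sqrt\mu\ge1$. So
(\ref{main_bd}) implies (\ref{sqrt_bd}).
\end{proof}

\subsection{Remarks for the proofs}\label{remarks}

Let $p$ be the largest integer with $u_p=p-1$; it exists because $u_1=0$. By
Theorem \ref{defects} (b), once $u_j<j-1$ the same holds for all later $j$. So
the defects have the form
\begin{equation}\label{shape}
(0,1,\ldots,p-1;\ u_{p+1},u_{p+2},\ldots),\qquad
p-1\ge u_{p+1}\ge u_{p+2}\ge\cdots .
\end{equation}
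We call the list of positive entries after the semicolon the \textit{tail}. Its
sum is $\mu-\binom p2$. Since $\sum_{j\le p}(j-1)2^{-j}=1-(p+1)2^{-p}$,
Proposition \ref{count} and (\ref{length}) give
\begin{equation}\label{tail_bd}
\frac d{2^r}\le\frac{p+1}{2^p}-\sum_{j>p}\frac{u_j}{2^j}.
\end{equation}

If the tail has at most one entry, then (\ref{tail_bd}) is exactly the
conjectured bound (\ref{conj_bd}), with $\beta=p$ and $\nu=\mu-\binom p2$. If the
tail has a repeated entry, then Theorem \ref{defects} (c) and Proposition
\ref{interp} apply. The factor two in Theorem \ref{main} comes from long strictly
decreasing tails such as $(p-1,p-2,\ldots,1)$, which our argument does not exclude.

\section{The case of small excess}\label{sec_small}

For small $\mu$ there is little room for a strictly decreasing tail with more
than one entry. We keep the notation of Subsection \ref{remarks}.

\begin{Lem}\label{distinct}
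If $\mu\ge4$ and $d>3\cdot2^{r-4}$, then the entries of the tail are distinct,
and $\binom p2\le\mu\le2\binom p2$.
\end{Lem}
\begin{proof}
By (\ref{shape}), $p=1$ would force $\mu=0$. If $p=2$, then the tail consists of
$\mu-1\ge3$ ones, so $u_4=u_5=1$. If $p\ge3$ and the tail has a repeated entry,
then $u_j=u_{j+1}>0$ for some $j\ge p+1\ge4$. In both cases Theorem
\ref{defects} (c) gives property $\mathbf C_i$ for some $i\ge5$. Proposition
\ref{interp} then gives $d\le6\cdot2^{r-5}$, a contradiction. So the tail
consists of distinct integers between $1$ and $p-1$, and its sum is at most
$\binom p2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
The case $\mu=3$ is Theorem \ref{main} with $\beta=3$. The other four bounds
exceed $3\cdot2^{r-4}$, so we may assume that Lemma \ref{distinct} applies. It
gives $p=3$ for $\mu=4,5$, and $p=4$ for $\mu=7,8$. In each case the tail has
distinct entries with sum $1$ or $2$, so it has exactly one entry. Then
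(\ref{tail_bd}) is the bound (\ref{conj_bd}).
\end{proof}

\begin{Remk}[Excess six]\label{six}
If $\mu=6$ and $d>3\cdot2^{r-4}$, Lemma \ref{distinct} leaves two possibilities:
$p=4$ with empty tail, or $p=3$ with tail $(2,1)$. By (\ref{tail_bd}) they give
$d\le10\cdot2^{r-5}$ and $d\le11\cdot2^{r-5}$ respectively. This proves the
remaining entry of Figure \ref{compare}.
\end{Remk}

\begin{proof}[Proof of Corollary \ref{var}]
A general $r$-plane meets $X$ in $\deg X$ points in linearly general position
\cite[Chapter III, \S1]{ACGH}. It meets the intersection of the quadrics through
$X$ in a finite set. We reach this plane by successive general hyperplane
sections, and before each cut we have a nondegenerate variety. Such a variety
lies on no reducible quadric, so restriction to the hyperplane is injective on
its quadrics. Hence the $r+\mu$ quadrics through $X$ remain independent on the
$r$-plane, and Theorems \ref{main} and \ref{exact} apply.
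\end{proof}

\section{Examples and questions}\label{sec_ex}

\paragraph*{\textbf{Sharpness}}
The bound of Conjecture \ref{conj} is attained (compare \cite{EGH}). We give a
construction for completeness.

\begin{Ex}\label{ex_sharp}
Let the characteristic be zero and $0\le\nu<\beta<r$. Take a linearly normal
smooth curve in $\P^{\beta+2}$ of genus $g=\beta-\nu$ and degree $2\beta+2-\nu$.
The degree is at least $2g+2$, so the curve is projectively normal and its ideal
is generated by quadrics \cite{Gr1}. By Riemann--Roch there are
$\binom\beta2+\beta+1+\nu$ of them.

Form the cone over this curve in $\P^{r+1}$, and cut it by $r-\beta-1$ general
quadrics. The result is an integral arithmetically Cohen--Macaulay curve. Its
general hyperplane section consists of $(2\beta+2-\nu)2^{r-\beta-1}$ points in
uniform position in $\P^r$, cut out by $r+\binom\beta2+\nu$ independent quadrics.
So the bounds of Theorem \ref{exact} are sharp, and (\ref{main_bd}) can fail for
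every $\mu<\binom\beta2$.
\end{Ex}

Neither hypothesis of Theorem \ref{main} can be dropped. Points on a rational
normal curve show this for the finiteness of the intersection. For general
position we have the following standard example.

\begin{Ex}\label{ex_star}
Let $3\le\mu\le r-1$, and consider the quadrics
\[
x_i(x_i-x_0)\quad(1\le i\le r),\qquad x_1x_i\quad(2\le i\le\mu+1).
\]
They cut out $2^{r-1}+2^{r-1-\mu}$ points which span $\P^r$, so equality holds in
(\ref{old_bd}). Most of these points lie in the hyperplane $x_1=0$.
\end{Ex}

\paragraph*{\textbf{Further bounds}}
By Subsection \ref{remarks}, a positive answer to the first question below would
prove Conjecture \ref{conj}, for points in linearly general position.

\begin{Qu}
\begin{itemize}
\item[(a)] Does (\ref{conj_bd}) hold when the tail has two or more entries? By
Remark \ref{six}, the first case to decide is the sequence of defects
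$(0,1,2;\,2,1,0,\ldots,0)$.
\item[(b)] Does Corollary \ref{var} remain true if $X$ is only assumed to be an
irreducible component of the intersection of its quadrics? Our proof of Lemma
\ref{division} needs a system without base points, so it does not allow other
components of larger dimension.
\end{itemize}
\end{Qu}

\end{document}
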